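\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Wave maps with supercritical random data]{Global wave maps with supercritical random data in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

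\begin{abstract}
We study wave maps from $\R^{1+d}$, $d\ge3$, into a real analytic manifold. The data are obtained from an arbitrary element of $H^s\times H^{s-1}$, $s>1$, by randomizing at unit scale in physical space and in frequency. For small initial data we prove global existence and scattering with high probability. For final data of any size we prove that the final-state problem almost surely has a unique solution. The required regularity is arbitrarily close to that of the energy space in every dimension, while the deterministic threshold is $d/2$. The proof combines time-weighted norms with an expansion in which the frequency separating random from deterministic inputs is chosen term by term.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The wave maps equation}

Wave maps are the Lorentzian counterpart of harmonic maps and appear in physics as nonlinear sigma models. Let $\mathcal M$ be a real analytic Riemannian manifold. Near a base point we fix analytic coordinates whose Christoffel symbols satisfy $\Gamma(0)=0$, for example normal coordinates, or stereographic coordinates on a sphere. A wave map $u\colon\R^{1+d}\to\mathcal M$ then solves
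\begin{equation}\label{eq:WM}
 \Box u^a+\Gamma^a_{bc}(u)\,Q(u^b,u^c)=0,
\end{equation}
where $\Box=\partial_t^2-\Delta$ and $Q(u,v)=\partial_tu\,\partial_tv-\nabla u\cdot\nabla v$. We suppress the indices from now on and write $\partial u=(\partial_tu,\nabla u)$ and $u[t]=(u(t),\partial_tu(t))$.

The conserved energy is at the level of $\dot H^1\times L^2$, whereas the scaling $u(\lambda t,\lambda x)$ preserves $\dot H^{d/2}\times\dot H^{d/2-1}$. Local wellposedness for $s>d/2$ is due to Klainerman, Machedon, and Selberg~\cite{KM,KS}. Global regularity for small critical data was proved by Tao~\cite{Tao} for spheres; see~\cite{SS,Tat} for more general targets.

Below $d/2$ there is no such theorem. For $d\ge3$ and $\mathcal M=S^d$, the function $x/(\sqrt{d-2}\,(1-t))$ solves~\eqref{eq:WM} in stereographic coordinates, see~\cite{Sh,BB}. After a cutoff and a rescaling it gives smooth data which lead to blow-up and are arbitrarily small in $H^s\times H^{s-1}$ for $1\le s<d/2$. The question addressed here is whether global existence nevertheless holds for typical small data in these spaces.

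\subsection{Randomization}

Random data have been used to pass below deterministic thresholds since~\cite{Bo,BT}. Geometric wave equations are difficult in this respect, because low-high interactions are not smoothing. Iterates of null form equations were bounded in~\cite{CCMNS}, and a local theory for a derivative nonlinear wave equation was developed in~\cite{Br1}. Burq and Krieger~\cite{BK} obtained global solutions with small supercritical data for a model equation of wave maps type on $\R^{1+3}$. They combined an angular, a radial, and a Wiener randomization. Krieger, L\"uhrmann, and Staffilani~\cite{KLS} proved a small data global result below scaling for the Maxwell--Klein--Gordon system on $\R^{1+4}$. Wave maps with Brownian data in one space dimension were treated in~\cite{BLS}. We do not know of an earlier global result for~\eqref{eq:WM} with rough supercritical data in general dimension.

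We use the microlocal randomization of~\cite{Br2}. It is the composition of the physical-space randomization of~\cite{Mu} with the Wiener randomization. Fix an even, non-negative $\varphi\in C_c^\infty(\R^d)$ with $\sum_{k\in\Z^d}\varphi(\cdot-k)=1$. Let $\varphi_l=\varphi(\cdot-l)$, and let $\Pi_k$ be the Fourier multiplier with symbol $\varphi_k$.

Let $g_{k,l}$, $k,l\in\Z^d$, be real random variables with mean zero on a probability space $(\Omega,\PP)$. We assume that $g_{-k,l}=g_{k,l}$, that they are otherwise independent, and that for some $c>0$
\begin{equation}\label{eq:subg}
 \mathbb E\,e^{xg_{k,l}}\le e^{cx^2}\qquad\text{for all }x\in\R,\ k,l\in\Z^d.
\end{equation}
Random signs and standard Gaussians are examples. For a pair $f=(f_0,f_1)$ of real vector-valued functions we set
\begin{equation}\label{eq:rand}
 f^\omega=\sum_{k,l\in\Z^d}g_{k,l}(\omega)\,\Pi_k(\varphi_lf).
\end{equation}
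If $f\in H^s\times H^{s-1}$, the series converges in $L^2(\Omega,H^s\times H^{s-1})$.

No Sobolev regularity is gained in this way. The squared Sobolev norms of the pieces add up to a quantity comparable to the squared norm of $f$. Hence, for standard Gaussians, $f^\omega$ lies in $H^{s'}\times H^{s'-1}$ with positive probability only if $f$ does.

\subsection{Main results}

The solutions that we construct obey
\begin{equation}\label{eq:decay}
 \sup_t\Big(\la t\ra^{1-12\nu}\|u(t)\|_{L^\infty}+\la t\ra^{14\nu}\|\partial u(t)\|_{L^\infty}\Big)<\infty
\end{equation}
for a small $\nu>0$. In particular they are Lipschitz continuous.

\begin{thm}\label{thm:Cauchy}
Let $d\ge3$ and $s>1$, and let $\nu>0$ be sufficiently small. There are $C,c>0$ such that the following holds for every $f\in H^s(\R^d)\times H^{s-1}(\R^d)$. With probability at least
\[
 1-C\exp\big(-c\|f\|_{H^s\times H^{s-1}}^{-2}\big),
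\]
equation~\eqref{eq:WM} has a global solution with $u[0]=f^\omega$ and $u[\cdot]\in C(\R,H^1\times L^2)$ which satisfies~\eqref{eq:decay}. It is unique among Lipschitz solutions with $u[\cdot]\in C(\R,H^1\times L^2)$. Moreover, there are free waves $z_\pm$ such that
\[
 \|u[t]-z_\pm[t]\|_{H^1\times L^2}\longrightarrow0\qquad\text{as }t\to\pm\infty.
\]
\end{thm}

In the final-state problem no smallness is needed, and the conclusion holds almost surely.

\begin{thm}\label{thm:final}
Let $d,s,\nu$ be as above and let $f\in H^s(\R^d)\times H^{s-1}(\R^d)$. Denote by $z^\omega$ the free wave with $z^\omega[0]=f^\omega$. For almost every $\omega$ there are $T\ge1$ and a unique solution of~\eqref{eq:WM} with $u[\cdot]\in C([T,\infty),H^1\times L^2)$ which satisfies~\eqref{eq:decay} and
\[
 \|u[t]-z^\omega[t]\|_{H^1\times L^2}\longrightarrow0\qquad\text{as }t\to\infty.
\]
\end{thm}

\begin{rem}
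The theorems reach almost $d/2-1$ derivatives below scaling. The proofs apply to every system~\eqref{eq:WM} in which $\Gamma$ is analytic near $0$ and $\Gamma(0)=0$. They do not cover the endpoint $s=1$ or targets which are only smooth, and we do not claim that the condition $s>1$ is necessary.
\end{rem}

The proof has two parts. The first concerns decay. Each piece in~\eqref{eq:rand} is integrable, so the dispersive estimate applies to it, and time-weighted norms retain this decay after summation. This mechanism comes from the work of Murphy~\cite{Mu} and Nakanishi--Yamamoto~\cite{NY} on Schr\"odinger equations. Spitz~\cite{Sp} combined it with a normal form for the Zakharov system. In our setting a piece at frequency $M$ starts to disperse at time $M$. Thus $s>1$ is what makes $\partial z^\omega$ bounded and $\|z^\omega(t)\|_{L^\infty}$ almost integrable in time. Together with the null structure, such bounds on a solution give global energy estimates for the equation linearized around it.

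The second part is to propagate these bounds, since returning from $L^2$ to $L^\infty$ costs $d/2$ derivatives. We add the data in frequency blocks, as in~\cite{Br1,KLS}, and expand to high order with the low frequencies absorbed into a background, in the spirit of~\cite{DNY}. Suppose that the background has frequency $K$ and that $m$ inputs are treated as random. Then the loss is only $K^{Cm}$, however high the frequencies of these inputs are. No single choice of $K$ works for all terms, because many inputs may lie just above it. We show that every term either has a choice of $K$ for which this loss is affordable, or has so many inputs that a deterministic estimate suffices (Lemma~\ref{lem:threshold}). Holomorphic dependence on the amplitudes of the blocks lets us use a different background for each term.

Section~\ref{sec:prelim} contains the function spaces and the deterministic linear theory. Section~\ref{sec:random} treats free waves with random data, and Section~\ref{sec:multi} the nonlinear terms. The induction over frequency blocks is carried out in Section~\ref{sec:proof}.

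\section{Function spaces and other preliminaries}\label{sec:prelim}

\subsection{Notation and norms}

We may assume $1<s\le2$. We fix
\[
 \gamma=\frac{s-1}{20},\qquad \ep=\frac{s-1}{100},\qquad 0<\nu\le\frac{\ep}{16d},
\]
and set
\[
 r=\frac1{4\nu},\qquad \frac1p=\frac12-\frac2r,\qquad \rho=1-12\nu,\qquad \tau=14\nu,\qquad \beta=8dr.
\]
Note that $4d/r\le\ep$ and $\rho+\tau=1+2\nu$. The time interval is $I=\R$ for Theorem~\ref{thm:Cauchy} and $I=[T,\infty)$ for Theorem~\ref{thm:final}. Constants never depend on $I$. We put
\[
 \Theta=\sup_{t\in I}\la t\ra^{-\nu/4}\le1.
\]
Functions may be complex valued, and ``frequency'' always refers to the space variables.

We write $\|w\|_{L^q_\sigma B}=\|\la t\ra^\sigma w\|_{L^q(I,B)}$. Let $P_M$, $M=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections. For a norm $B$ which is invariant under spatial translations we set
\[
 \|w\|_{[B]}=\sum_MM^\ep\|P_Mw\|_B.
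\]
If $B_1\cdot B_2\subset B_3$, then
\begin{equation}\label{eq:Leibniz}
 \|vw\|_{[B_3]}\lesssim\|v\|_{[B_1]}\|w\|_{B_2}+\|v\|_{B_1}\|w\|_{[B_2]}.
\end{equation}
This follows from $vw=\sum_M(P_Mv\,P_{\le M}w+P_{<M}v\,P_Mw)$.

Let $\bD w=(w,\partial w)$. The two energy-type norms are
\[
 \|w\|_\cE=\|(\bD w,\Box w)\|_{[L^\infty L^2]},\qquad
 \|w\|_E=\|w\|_\cE+\|\bD w\|_{L^\infty_\tau L^p}.
\]
Random sums will be estimated in
\[
 \|w\|_W=\|w\|_{L^\beta_{\rho+\nu}L^r}+\|\bD w\|_{L^\beta_{\tau+\nu}(L^p\cap L^r)},
\]
where all exponents lie in $[2,\beta]$. The solution space $X\subset E$ is defined by
\begin{align*}
 \|w\|_Z&=\|w\|_W+\|\bD w\|_{[L^\infty L^\infty]}+\|\bD w\|_{L^\infty_\tau(L^p\cap L^\infty)}+\|w\|_{[L^\infty_\rho(L^r\cap L^\infty)]},\\
 \|w\|_V&=\|\Box w\|_{[L^\infty L^\infty]},\qquad
 \|w\|_X=\|w\|_\cE+\|w\|_Z+\|w\|_V.
\end{align*}
Sources are measured in $S=L^\infty_{1+\nu}(L^{r'}\cap L^2)$. We also use $\cH=H^1\times(L^2\cap\dot H^{-1})$.

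Finally we need norms which measure concentration near a frequency $\xi\in\R^d$ at a scale $K\ge1$. Let $\Pi^{K,\xi}_a$ be the multiplier with symbol $\varphi_a((\cdot-\xi)/K)$. These operators are uniformly bounded on all the spaces above. For any one $B$ of them, put
\[
 \|w\|_{B_{K,\xi}}=\sum_{a\in\Z^d}e^{|a|}\|\Pi^{K,\xi}_aw\|_B,\qquad B_K=B_{K,0}.
\]
For $K'\ge K$, a cube at scale $K$ meets only boundedly many cubes at scale $K'$. Comparing the weights gives
\begin{equation}\label{eq:mono}
 \|w\|_B\le\|w\|_{B_{K'}}\lesssim\|w\|_{B_K}\qquad(K'\ge K),
\end{equation}
and
\begin{equation}\label{eq:tail}
 \|\Pi_a^{K',0}w\|_B\lesssim_m e^{-2|a|}\|w\|_{B_{K,\xi}}\qquad(K'\ge2K,\ |\xi|\le mK').
\end{equation}

\subsection{The integral equation and a normal form}

Let
\[
 \cI F(t)=\int_{t_0}^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}F(t')\,dt',
\]
where $t_0=0$ if $I=\R$ and $t_0=\infty$ if $I=[T,\infty)$. Both problems take the form
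\begin{equation}\label{eq:int}
 u=z^\omega-\cI\big(\Gamma(u)Q(u,u)\big).
\end{equation}
The null structure enters only through the classical identity $2Q(u,v)=\Box(uv)-u\Box v-v\Box u$. We use it in the form
\begin{equation}\label{eq:NF}
\begin{aligned}
 2wQ(u,v)&=\Box(wuv)-G,\\
 G&=2uQ(w,v)+2vQ(w,u)+uv\,\Box w+wv\,\Box u+wu\,\Box v.
\end{aligned}
\end{equation}
Every term of $G$ contains $u$ or $v$ without a derivative.

\subsection{Time-weighted estimates for the wave equation}

\begin{lem}\label{lem:linear}
Let $w=z+\cI F$, where $z$ is a free wave, and let
\[
 \mathcal N=\|\bD z(0)\|_{[L^{r'}\cap L^2]}+\|F\|_{[S]}.
\]
Then $\|w\|_E\lesssim\mathcal N$. If the frequencies of $z$ and $F$ lie in a ball of radius $R\ge1$ with arbitrary center, then $\|w\|_X\lesssim R^d\mathcal N$.
\end{lem}

\begin{proof}
The bound in $\cE$ follows from the energy inequality and $L^{r'}\cap L^2\subset\dot H^{-1}$. For the decay estimates we use
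\[
 \int_\R\la t-t'\ra^{-\vartheta}\la t'\ra^{-1-\nu}\,dt'\lesssim\la t\ra^{-\vartheta},\qquad0<\vartheta<1,
\]
which transfers them from the propagator to $\cI F$.

Let $q\in\{p,r\}$ and $\vartheta=1-2/q$, so that $\vartheta=16\nu$ or $\vartheta=1-8\nu$. Since $(d-1)/2\ge1$, the dispersive estimate at frequencies of size $M\in2^\Z$ gives
\[
 \|e^{it|\nabla|}\|_{L^{q'}\to L^q}\lesssim M^{d\vartheta}\la Mt\ra^{-\vartheta}.
\]
For $M\le1$, Bernstein's inequality then bounds $|\nabla|^{-1}e^{it|\nabla|}\colon L^{r'}\to L^q$ by
\[
 M^{d(1-1/r-1/q)-1-\vartheta}\la t\ra^{-\vartheta}.
\]
The exponent of $M$ is positive for both values of $q$, so the low frequencies can be summed. For $M\ge1$ and $q=p$ the loss is $M^{4d/r}\le M^\ep$. We conclude that
\begin{equation}\label{eq:Lp}
 \|\bD w\|_{L^\infty_{16\nu}L^p}\lesssim\mathcal N,
\end{equation}
which proves the first assertion.

Now consider a unit cube at frequency $|k|\sim M\gg1$. Stationary phase in the directions orthogonal to $k$ bounds the kernel of $\Pi_ke^{it|\nabla|}$ by $C\la t/M\ra^{-(d-1)/2}$, as in~\cite{KT}. By interpolation,
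\[
 \|\Pi_k|\nabla|^{-1}e^{it|\nabla|}\|_{L^{r'}\to L^r}\lesssim M^{-1}\la t/M\ra^{-(1-8\nu)}\lesssim\la t\ra^{-(1-8\nu)}.
\]
We apply Bernstein's inequality on each cube and sum over $O(R^d)$ cubes. This gives
\[
 \|w\|_{[L^\infty_{1-8\nu}(L^r\cap L^\infty)]}\lesssim R^d\mathcal N.
\]
The remaining components of $X$ follow from this, from~\eqref{eq:Lp}, and from the bound in $\cE$, by Bernstein's inequality. For $W$ we use $1-8\nu>\rho+\nu+1/\beta$ and $16\nu>\tau+\nu+1/\beta$.
\end{proof}

The next lemma recovers the supremum norms from $W$.

\begin{lem}\label{lem:WZ}
If the frequencies of $w$ are bounded by $M\ge1$, then
\[
 \|w\|_Z\lesssim M^{3\ep}\|w\|_W+\|w\|_\cE.
\]
\end{lem}

\begin{proof}
By Bernstein's inequality,
\[
 \|w\|_Z\lesssim\|w\|_W+M^{2\ep}\big(\|w\|_{L^\infty_\rho L^r}+\|\bD w\|_{L^\infty_\tau(L^p\cap L^r)}\big).
\]
Since $\partial_t^2w=\Box w+\Delta w$, we also have $\|\partial_t\bD w\|_{L^\infty L^q}\lesssim M^d\|w\|_\cE$ for $q\ge2$. Now apply
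\[
 \|v(t)\|_{L^q}\le h^{-1/\beta}\|v\|_{L^\beta([t,t+h],L^q)}+h\|\partial_tv\|_{L^\infty L^q}
\]
to $v=w$ and $v=\bD w$ with $h=(M\la t\ra)^{-2d}$. For this choice $h^{-1/\beta}=(M\la t\ra)^\nu$, and the claim follows.
\end{proof}

Applying the lemma to each cube at scale $N$, we obtain
\begin{equation}\label{eq:star}
 \|w\|_{Z_N}\lesssim N^{3\ep}\|w\|_{*,N}+\|w\|_{E_N},\qquad
 \|w\|_{*,N}:=\sum_a\la a\ra e^{|a|}\|\Pi_a^{N,0}w\|_W.
\end{equation}

\section{Free waves with randomized data}\label{sec:random}

\subsection{Probabilistic estimates}

We use two standard facts about independent variables $g_\alpha$ satisfying~\eqref{eq:subg}. By~\cite[Lemma~3.1]{BT},
\begin{equation}\label{eq:Khin}
 \Big\|\sum_\alpha b_\alpha g_\alpha\Big\|_{L^\mu(\Omega)}\lesssim\sqrt\mu\,\|b\|_{\ell^2}\qquad(\mu\ge2).
\end{equation}
The decoupling inequality~\cite[Theorem~3.1.1]{PG} concerns sums $\sum b_{\alpha_1\dots\alpha_m}g_{\alpha_1}\cdots g_{\alpha_m}$ over distinct indices. It bounds their $L^\mu$ norm by $C_m$ times that of the same sum formed with $m$ independent copies of $(g_\alpha)$. Iterating~\eqref{eq:Khin} therefore bounds this norm by $C_m\mu^{m/2}\|b\|_{\ell^2}$.

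From now on $\alpha=(k,l)$ labels the variables in~\eqref{eq:rand}.

\begin{lem}\label{lem:chaos}
Let $B=W$ or $B=\cH$, and suppose that $\|w_{\alpha_1\dots\alpha_m}\|_B\le c^1_{\alpha_1}\cdots c^m_{\alpha_m}$. Then finite sums satisfy
\[
 \Big\|\sum g_{\alpha_1}\cdots g_{\alpha_m}w_{\alpha_1\dots\alpha_m}\Big\|_{L^\mu(\Omega,B)}\lesssim_m\mu^{m/2}\prod_{i=1}^m\|c^i\|_{\ell^2}\qquad(\mu\ge\beta).
\]
\end{lem}

\begin{proof}
After merging $(k,l)$ with $(-k,l)$ we may assume that the variables are independent. Split the sum according to the partition of $\{1,\dots,m\}$ which records equal indices.

Fix the indices of the classes with at least two elements. The sum over the remaining $m'$ indices involves distinct variables, which are independent of the fixed ones. Apply the scalar estimate pointwise. All exponents in $B$ lie in $[2,\mu]$, so Minkowski's inequality bounds this sum by $C_m\mu^{m'/2}$ times the $\ell^2$ sum of the $B$-norms of its coefficients.

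The fixed indices are summed by the triangle inequality. A class $\mathcal C$ with $|\mathcal C|\ge2$ contributes
\[
 \sum_\alpha\|g_\alpha^{|\mathcal C|}\|_{L^\mu}\prod_{i\in\mathcal C}c^i_\alpha\lesssim_m\mu^{|\mathcal C|/2}\prod_{i\in\mathcal C}\|c^i\|_{\ell^2}.\qedhere
\]
\end{proof}

\subsection{Frequency blocks}

The following is a unit-scale analogue of~\cite[Corollary~3.4]{Sp}.

\begin{lem}\label{lem:pieces}
For $\sigma\ge0$ we have $\sum_{k,l}\la k\ra^{2\sigma}\|\Pi_k(\varphi_lh)\|_{L^1}^2\lesssim\|h\|_{H^\sigma}^2$.
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
 \|\Pi_k(\varphi_lh)\|_{L^1}\lesssim\|\la x-l\ra^d\Pi_k(\varphi_lh)\|_{L^2}\lesssim\sum_{|\iota|\le d}\big\|\mathcal F\big((x-l)^\iota\varphi_lh\big)\big\|_{L^2(\operatorname{supp}\varphi_k)}.
\]
The weighted square sum over $k$ is thus at most $C\sum_\iota\|(x-l)^\iota\varphi_lh\|_{H^\sigma}^2$. The sum of this over $l$ is $O(\|h\|^2_{H^\sigma})$. This is clear for integer $\sigma$ and follows in general by interpolation.
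\end{proof}

Write $\delta=\|f\|_{H^s\times H^{s-1}}$. For $\alpha=(k,l)$ let $z_\alpha$ be the free wave with data $\Pi_k(\varphi_lf)$, and put
\[
 c_\alpha=\|z_\alpha\|_X+\|z_\alpha[0]\|_\cH.
\]
Lemmas~\ref{lem:linear} and~\ref{lem:pieces}, together with Bernstein's inequality on unit cubes, give
\[
 \sum_\alpha\la k\ra^{2(s-1-\ep)}c_\alpha^2\lesssim\delta^2.
\]

We use the scales $N_j=4^{2^j}$, $j\in\Z$, so that $N_j=N_{j-1}^2$. Block $0$ consists of the indices with $|k|\le N_0$. For $j\ge1$, block $j$ consists of those with $N_{j-1}<|k|\le N_j$. Blocks with negative index are empty. Different blocks carry independent variables, and
\begin{equation}\label{eq:block}
 \Big(\sum_{\alpha\in\text{block }j}c_\alpha^2\Big)^{1/2}\lesssim\delta N_j^{-8\gamma}.
\end{equation}

\begin{prop}\label{prop:free}
For $\mu\ge\beta$ the series $z_j=\sum_{\alpha\in\text{\rm block }j}g_\alpha z_\alpha$ converges in $L^\mu(\Omega,X_{N_j})$, and
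\[
 \|z_j\|_{L^\mu(\Omega,X_{N_j})}\lesssim\sqrt\mu\,\delta N_j^{-7\gamma}.
\]
\end{prop}

\begin{proof}
Let $z$ be a free wave with frequencies $O(N_j)$. Lemma~\ref{lem:WZ} and the energy inequality give
\[
 \|z\|_{X_{N_j}}\lesssim\|z\|_X\lesssim N_j^{3\ep}\big(\|z\|_W+\|z[0]\|_\cH\big).
\]
We apply this to finite subsums and use Lemma~\ref{lem:chaos}, \eqref{eq:block}, and $3\ep\le\gamma$.
\end{proof}

\section{Multilinear estimates}\label{sec:multi}

\subsection{Duhamel terms}

For $n\ge3$ define
\[
 T_n(u_1,\dots,u_n)=\cI\big(u_1\cdots u_{n-2}\,Q(u_{n-1},u_n)\big).
\]
In the next proposition any one of the factors may be placed in the weaker space $E$.

\begin{prop}\label{prop:multi}
Let $u_1,\dots,u_n\in X$, and suppose that the sum of their frequency supports lies in a ball of radius $R\ge1$. Then for every $i$,
\begin{align*}
 \|T_n(u_1,\dots,u_n)\|_E+R^{-d}\|T_n(u_1,\dots,u_n)\|_X&\le(C\Theta)^n\|u_i\|_E\prod_{i'\ne i}\|u_{i'}\|_X,\\
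 \|T_n(u_1,\dots,u_n)\|_V&\le(C\Theta)^n\prod_{i'}\|u_{i'}\|_Z.
\end{align*}
\end{prop}

\begin{proof}
The second estimate follows from~\eqref{eq:Leibniz}, since each undifferentiated factor decays like $\la t\ra^{-\rho}$.

For the first, write $w=u_i$ and
\begin{gather*}
 A=L^\infty_\rho(L^r\cap L^\infty),\qquad B=L^\infty_\tau L^p,\qquad B^+=L^\infty_\tau(L^p\cap L^\infty),\\
 H=L^\infty L^2,\qquad H^+=L^\infty(L^2\cap L^\infty).
\end{gather*}
Since $\frac1r+\frac1p+\frac12=\frac1{r'}$ and $\frac1p+\frac2r=\frac12$, H\"older's inequality gives
\begin{equation}\label{eq:Holder}
 A\cdot B\cdot H^+\subset S,\qquad A\cdot B^+\cdot H\subset S.
\end{equation}
These products decay like $\la t\ra^{-1-2\nu}$, so both inclusions hold with constant $O(\Theta^4)$. Because $\bD$ contains the gradient, we also have $\|v\|_{[B]}\lesssim\|\bD v\|_B$, and likewise for $B^+$.

\emph{Case 1: $w$ is one of the differentiated factors.} Let $v$ be the other one. We place $u_1$ in $[A]$ and use~\eqref{eq:Leibniz}. If the weight $M^\ep$ falls on $\partial w$, we take $\partial w\in[H]$ and $\partial v\in B^+$. Otherwise we take $\partial w\in B$ and $\partial v\in[H^+]$. The remaining $n-3$ factors are placed in $[L^\infty L^\infty]$, and the decay of each of them gives a factor $\Theta$. This bounds the source in $[S]$, and Lemma~\ref{lem:linear} applies.

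\emph{Case 2: $w$ is undifferentiated and $n\ge4$.} We place $w$ in $[B]$, another undifferentiated factor in $[A]$, and $Q(u_{n-1},u_n)$ in $[H^+]$. The remaining $n-4$ factors are treated as in Case~1.

\emph{Case 3: $w$ is undifferentiated and $n=3$.} Call the other two factors $u$ and $v$. By~\eqref{eq:NF},
\[
 2T_3(w,u,v)=wuv-\cI G-y.
\]
Here $y$ is the free wave with $y[0]=(wuv)[0]$ if $I=\R$, and $y=0$ otherwise.

The first two terms of $G$ were estimated in Case~1. The term $uv\,\Box w$ lies in $[A]\cdot[B^+]\cdot[H]$, and the last two lie in $[A]\cdot[B]\cdot[H^+]$. If $I=\R$, then $\Theta=1$ and $\bD(wuv)(0)$ is bounded in $[L^1\cap L^2]$. Lemma~\ref{lem:linear} therefore handles $\cI G+y$.

It remains to estimate the boundary term $wuv$. Every term of $\bD(wuv)$ contains $u$ or $v$ without a derivative. When~\eqref{eq:Leibniz} is applied to $wQ(u,v)$, at least one of $\partial u$ and $\partial v$ carries no weight and can be placed in $L^\infty_\tau L^\infty$. Hence
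\begin{multline*}
 \|wuv\|_{[L^\infty_{1+2\nu}L^2]}+\|\bD(wuv)\|_{[L^\infty_\rho L^2]}+\|\bD(wuv)\|_{L^\infty_\rho L^p}\\
 +\|\Box(wuv)\|_{[L^\infty_\tau L^2]}\lesssim\|w\|_E\|u\|_X\|v\|_X.
\end{multline*}
This controls $\|wuv\|_E$ and, by Bernstein's inequality, $R^{-d}\|wuv\|_X$. In each component the decay exceeds what is required by at least $\la t\ra^{-\nu}$, which gives the factor $\Theta^4$.
\end{proof}

We absorb $\Theta$ by a change of unknown. Put
\[
 \cT(u)=-\Theta^{-1}\cI\big(\Gamma(\Theta^{-1}u)Q(u,u)\big).
\]
Then $\Theta^{-1}u$ solves~\eqref{eq:int} if and only if
\begin{equation}\label{eq:scaled}
 u=\Theta z^\omega+\cT(u).
\end{equation}
Let $\cT^m_u$ be the $m$-th derivative of $\cT$ at $u$ divided by $m!$, and abbreviate
\[
 \|w\|_{Y_{K,\xi}}=\|w\|_{E_{K,\xi}}+K^{-d}\|w\|_{X_{K,\xi}},\qquad Y_K=Y_{K,0}.
\]

\begin{cor}\label{cor:multi}
There is $\eta>0$ such that for every $K\ge1$ the map $\cT$ is holomorphic on a neighborhood of the ball $\|u\|_{X_K}\le\eta$, with values in $X_K$. For $u$ in this ball and $\xi=\xi_1+\dots+\xi_m$,
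\begin{align}
 \|\cT_u^1w\|_{Y_{K,\xi}}&\le\tfrac12\|w\|_{E_{K,\xi}},\label{eq:T1}\\
 \|\cT^m_u(w_1,\dots,w_m)\|_{Y_{K,\xi}}&\le C^m\prod_i\|w_i\|_{X_{K,\xi_i}},\label{eq:Tm}\\
 \|\cT^m_u(w_1,\dots,w_m)\|_{V_{K,\xi}}&\le C^m\prod_i\|w_i\|_{Z_{K,\xi_i}}.\label{eq:TV}
\end{align}
\end{cor}

\begin{proof}
Decompose the arguments of $T_n$ into cubes at scale $K$, with indices $a_1,\dots,a_n$. The output then has frequencies in a ball of radius $CnK$. It meets at most $(Cn)^d$ cubes, and their indices satisfy $|a|\le\sum|a_i|+Cn$. Thus Proposition~\ref{prop:multi} holds for the norms at scale $K$, with $R$ replaced by $K$, with the centers added, and with a larger $C$.

Since $\Gamma$ is analytic and vanishes at $0$, the map $\cT$ is a series of terms $\Theta^{1-n}T_n$, $n\ge3$, whose coefficients have total size at most $C^n$ in degree $n$. Summing this series and its derivatives gives the assertions. The constant in~\eqref{eq:T1} is $O(\eta^2)$, so it is at most $\frac12$ for small $\eta$.
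\end{proof}

\subsection{Expansion around a background}

We call $u$ a \emph{background at scale $K$} if $\|u\|_{X_{K'}}\le\eta/2$ for all $K'\ge K$. By~\eqref{eq:T1} the Neumann series for $\Phi^1_u=(1-\cT^1_u)^{-1}$ converges on $X_{K,\xi}$, and
\begin{equation}\label{eq:Neumann}
 \|\Phi^1_uh-h\|_{Y_{K,\xi}}\le\|h\|_{E_{K,\xi}}.
\end{equation}
For $m\ge2$ we define $m$-linear maps recursively by
\begin{equation}\label{eq:Phi}
 \Phi^m_u=\Phi^1_u\sum_{b=2}^m\ \sum_{m_1+\dots+m_b=m}\cT^b_u(\Phi^{m_1}_u,\dots,\Phi_u^{m_b}),
\end{equation}
where the $m$ arguments are distributed in their given order. If $u=z+\cT(u)$, then $U=u+\sum_m\Phi_u^m(h,\dots,h)$ is the unique formal power series in $h$ which has constant term $u$ and solves $U=z+h+\cT(U)$. Induction with~\eqref{eq:Tm} and~\eqref{eq:Neumann} gives
\begin{equation}\label{eq:Phibound}
 \|\Phi^m_u(h_1,\dots,h_m)\|_{X_{K,\xi_1+\dots+\xi_m}}\lesssim_mK^{d(2m-1)}\prod_i\|h_i\|_{X_{K,\xi_i}}.
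\end{equation}
The loss here does not depend on the centers $\xi_i$. This leads to the main probabilistic estimate.

\begin{lem}\label{lem:random}
Let $i<j$, $j\ge0$, and let $u$ be a deterministic background at scale $N_i$. If $i<\ell_1,\dots,\ell_m\le j$ and $\mu\ge\beta$, then
\[
 \Big\|\,\|\Phi_u^m(z_{\ell_1},\dots,z_{\ell_m})\|_{*,N_j}\Big\|_{L^\mu(\Omega)}\lesssim_mN_i^{2dm}(\sqrt\mu\,\delta)^m\prod_{b=1}^mN_{\ell_b}^{-8\gamma}.
\]
\end{lem}

\begin{proof}
Set $K=N_i$ and $N=N_j$, so that $N\ge2K$. For $\alpha=(k,l)$ we have $\|z_\alpha\|_{X_{K,k}}\lesssim c_\alpha$. If $\alpha_b$ belongs to block $\ell_b$, then~\eqref{eq:Phibound} and~\eqref{eq:tail} give
\[
 \|\Pi_a^{N,0}\Phi_u^m(z_{\alpha_1},\dots,z_{\alpha_m})\|_W\lesssim_me^{-2|a|}K^{2dm}c_{\alpha_1}\cdots c_{\alpha_m}.
\]
For each $a$ we apply Lemma~\ref{lem:chaos} and~\eqref{eq:block} to finite partial sums of the blocks. We can pass to the limit by Proposition~\ref{prop:free}, because $\Phi^m_u$ is continuous on $X_N$. Summing over $a$ with the weight $\la a\ra e^{|a|}$ completes the proof.
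\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

Consider a term with $n_\ell$ inputs from block $\ell$. On a logarithmic scale, the loss in Lemma~\ref{lem:random} is proportional to $2^i\sum_{\ell>i}n_\ell$, and the gain is proportional to $\sum_{\ell>i}n_\ell2^\ell$. The next lemma says that the gain dominates for some $i$, unless the term has very many inputs.

\begin{lem}\label{lem:threshold}
Let $\kappa>0$ and $J\ge2$. Let $n_\ell$, $j-J<\ell\le j$, be non-negative integers with $n_j\ge1$ and
\[
 \sum_\ell n_\ell2^\ell<(1+\kappa)^{J-2}\,2^{j-1}.
\]
Then there is $i$ with $j-J<i<j$ such that
\begin{equation}\label{eq:threshold}
 2^i\sum_{\ell>i}n_\ell\le\kappa\sum_{\ell>i}n_\ell2^\ell.
\end{equation}
\end{lem}

\begin{proof}
Put $L_i=2^i\sum_{\ell>i}n_\ell$, $G_i=\sum_{\ell>i}n_\ell2^\ell$, and $H_i=G_i-2L_i$. Then $0\le H_i\le G_i$ and $H_{i-1}=H_i+L_i$. In particular $H_{j-2}\ge L_{j-1}\ge2^{j-1}$.

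Whenever~\eqref{eq:threshold} fails for an index $i$, we have $H_{i-1}\ge(1+\kappa)H_i$. If it failed for all $i$ in the stated range, we would get $G_{j-J}\ge H_{j-J}\ge(1+\kappa)^{J-2}2^{j-1}$. This contradicts the hypothesis.
\end{proof}

\begin{prop}\label{prop:main}
With probability at least $1-Ce^{-c/\delta^2}$ there is a real-valued $u\in X$ with $\|u\|_X\le\eta$ and $u=z^\omega+\cT(u)$. The constants do not depend on $I$ or $f$.
\end{prop}

\begin{proof}
\emph{Step 1: Parameters and induction hypothesis.}
Fix an integer $n_*\ge d/(2\gamma)$ and let $\kappa=\gamma/(2d)$. Choose $J$ so large that, with $\theta=\gamma/(Jn_*)$,
\begin{equation}\label{eq:J}
 2\big(n_*+2d/\theta\big)<(1+\kappa)^{J-2}.
\end{equation}
This is possible because the left-hand side grows linearly in $J$. A small constant $\zeta\in(0,1)$ will be chosen at the end. All implicit constants below are independent of $\zeta$ and $j$.

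Let $\DD_j$ be the set of complex vectors $\lambda=(\lambda_0,\dots,\lambda_j)$ such that
\begin{alignat*}{2}
 \lambda_\ell&=1&&\text{for }\ell\le j-J,\\
 |\lambda_\ell|&\le R_{\ell,j}:=N_\ell^{\gamma(1-(j-\ell)/J)}\qquad&&\text{for }\ell>j-J.
\end{alignat*}
We construct decreasing events $\Omega_j$, depending only on the blocks up to $j$. On $\Omega_j$ we construct functions $u_j\colon\DD_j\to X_{N_j}$, again depending only on these blocks. They are continuous, holomorphic in the interior of the polydisc, and real for real $\lambda$. They satisfy
\begin{gather}
 u_j=\sum_{\ell\le j}\lambda_\ell z_\ell+\cT(u_j),\qquad u_j|_{\lambda_j=0}=u_{j-1},\label{eq:ind1}\\
 \|u_j-u_{j-1}\|_{X_{N_j}}\le C_1\zeta N_j^{-2\gamma},\qquad u_j\text{ is a background at scale }N_j.\label{eq:ind2}
\end{gather}
For $j<0$ we take $u_j=0$ and $\Omega_j=\Omega$.

Suppose that the construction has reached $j-1$. Write $N=N_j$ and $u=u_{j-1}$. We set $\lambda_\ell=1$ for $\ell\le j-J$. The remaining variables of $u$ are the $\lambda_\ell$ with $\ell\ge0$ and $j-J<\ell<j$. For $0\le n\le n_*$, let $\DD^{(n)}$ be the polydisc in these variables with radii $R_{\ell,j-1}N_\ell^{-n\theta}$. The radii of $\DD^{(n_*)}$ are exactly $R_{\ell,j}$. On $\DD^{(0)}$ define
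\[
 v_n=\Phi^n_u(z_j,\dots,z_j),\qquad1\le n\le n_*.
\]
Our main task is to prove that, on a suitable event $\Omega_j$,
\begin{equation}\label{eq:claim}
 \|v_n\|_{X_N}\lesssim(\zeta N^{-3\gamma})^n\qquad\text{on }\DD^{(n)}.
\end{equation}

\emph{Step 2: Taylor coefficients of low order.}
Expand $v_n=\sum_\bn v_{n,\bn}\lambda^\bn$, where $\bn=(n_\ell)_{\ell<j}$. We say that $\bn$ has \emph{low order} if
\[
 \prod_{\ell<j}N_\ell^{n_\ell}\le N^{2d/\theta}.
\]
Only indices $\ell>j-J$ occur. Hence the number of such $\bn$ and their lengths are bounded independently of $j$.

Fix $n\le n_*$ and $\bn$ of low order, and put $n_j=n$. Then $\sum_{\ell\le j}n_\ell2^\ell\le(n_*+2d/\theta)2^j$. By~\eqref{eq:J} and Lemma~\ref{lem:threshold} there is a deterministic index $i<j$ such that, with $m=\sum_{\ell>i}n_\ell$,
\begin{equation}\label{eq:afford}
 N_i^{2dm}\le\prod_{i<\ell\le j}N_\ell^{\gamma n_\ell}.
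\end{equation}

Let $\lambda'$ denote the variables with index at most $i$. The function $u+\sum_{n'\le n_*}\lambda_j^{n'}v_{n'}$ solves the equation in~\eqref{eq:ind1} modulo $\lambda_j^{n_*+1}$. It reduces to $u_i(\lambda')$ when $\lambda_{i+1}=\dots=\lambda_j=0$. By uniqueness of formal solutions, its coefficient $\Sigma(\lambda')$ of $\prod_{\ell>i}\lambda_\ell^{n_\ell}$ is a sum of at most $m!$ terms
\[
 \Phi^m_{u_i(\lambda')}(z_{\ell_1},\dots,z_{\ell_m}),
\]
in which each $\ell>i$ occurs $n_\ell$ times. This formula defines $\Sigma$ on all of $\Omega_i$.

Now $v_{n,\bn}$ is a Taylor coefficient of $\Sigma$. On $\Omega_{j-1}$, Cauchy's formula in $\lambda'$ gives
\[
 \sup_{\DD^{(0)}}\|v_{n,\bn}\lambda^\bn\|_{*,N}\le\Xi_{n,\bn}:=\mathbf 1_{\Omega_i}\prod_{i<\ell<j}N_\ell^{\gamma n_\ell}\int\|\Sigma(\lambda')\|_{*,N}\,d\lambda'.
\]
The integral is the average over the torus $|\lambda_\ell|=R_{\ell,j-1}$, which lies in $\DD_i$. It is omitted if there are no variables $\lambda'$.

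Both $\Omega_i$ and $u_i$ are independent of the blocks above $i$. We may therefore condition on the blocks up to $i$ and apply Lemma~\ref{lem:random} for each $\lambda'$. Minkowski's inequality and~\eqref{eq:afford} yield
\begin{equation}\label{eq:Xi}
 \|\Xi_{n,\bn}\|_{L^\mu(\Omega)}\lesssim(\sqrt\mu\,\delta)^mN^{-7\gamma n}.
\end{equation}

Let $\Omega_j$ be the subset of $\Omega_{j-1}$ on which
\begin{equation}\label{eq:event}
 \|z_j\|_{X_N}\le\zeta N^{-5\gamma}\qquad\text{and}\qquad\Xi_{n,\bn}\le(\zeta N^{-5\gamma})^n
\end{equation}
for all $n\le n_*$ and all $\bn$ of low order. Take $\mu=c_0\zeta^2\delta^{-2}$ with $c_0$ small. We may assume $\mu\ge\beta$, since otherwise the proposition holds trivially for a large $C$. As $m\ge n$, Markov's inequality, \eqref{eq:Xi}, and Proposition~\ref{prop:free} give
\begin{equation}\label{eq:prob}
 \PP(\Omega_{j-1}\setminus\Omega_j)\lesssim e^{-\mu}N^{-2\gamma}.
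\end{equation}

\emph{Step 3: Proof of~\eqref{eq:claim}.}
We work on $\Omega_j$ and use induction on $n$. First,
\begin{equation}\label{eq:Yn}
 \|v_n\|_{E_N}+N^{-d}\|v_n\|_{X_N}\lesssim(\zeta N^{-3\gamma})^n\qquad\text{on }\DD^{(n-1)}.
\end{equation}
For $n=1$ this follows from~\eqref{eq:event} and~\eqref{eq:Neumann}. For $n\ge2$ it follows from~\eqref{eq:Phi}, \eqref{eq:Tm}, \eqref{eq:Neumann}, and the bound~\eqref{eq:claim} for the lower orders.

Cauchy's estimates now give, on the smaller polydisc $\DD^{(n)}$,
\[
 \|v_{n,\bn}\lambda^\bn\|_{Y_N}\lesssim(\zeta N^{-3\gamma})^n\prod_{\ell<j}N_\ell^{-\theta n_\ell}.
\]
If $\bn$ does not have low order, the last product is at most $N^{-d}\prod_\ell2^{-\theta n_\ell}$. The sum of all these terms is therefore $O((\zeta N^{-3\gamma})^n)$ in $X_N$.

For each of the boundedly many terms of low order, \eqref{eq:star} and~\eqref{eq:event} give
\[
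 \|v_{n,\bn}\lambda^\bn\|_{Z_N}\lesssim N^{3\ep}(\zeta N^{-5\gamma})^n+(\zeta N^{-3\gamma})^n\lesssim(\zeta N^{-3\gamma})^n.
\]
This proves the $Z_N$ part of~\eqref{eq:claim}. The $\cE_N$ part is contained in~\eqref{eq:Yn}.

Up to the free wave $z_j$ when $n=1$, the function $v_n$ is the sum of the terms $\cT_u^b(v_{m_1},\dots,v_{m_b})$ with $b\ge1$ and $m_1+\dots+m_b=n$. So the $V_N$ part follows from~\eqref{eq:TV} and the $Z_N$ bounds just proved.

\emph{Step 4: The remainder.}
On $\DD^{(n_*)}$ put $U=\sum_{n\le n_*}\lambda_j^nv_n$. By~\eqref{eq:claim}, $\|U\|_{X_N}\le\eta/2$ whenever $|\lambda_j|\le c\zeta^{-1}N^{3\gamma}$. On this disc, $\cT(u+U)-\cT(u)$ is holomorphic in $\lambda_j$, and it is bounded by $\eta$ in $Y_N$ because of~\eqref{eq:T1}. Its Taylor polynomial of degree $n_*$ is $U-\lambda_jz_j$.

Thus, for $|\lambda_j|\le N^\gamma$ and small $\zeta$, the error
\[
 e=\lambda_jz_j+\cT(u+U)-\cT(u)-U
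\]
satisfies
\[
 \|e\|_{Y_N}\lesssim(\zeta N^{-2\gamma})^{n_*+1}\le\zeta N^{-d-2\gamma}.
\]
We also have $\|U\|_{X_N}\lesssim\zeta N^{-2\gamma}$ there.

Consider the map
\[
 w\longmapsto e+\cT(u+U+w)-\cT(u+U)
\]
on the ball $\|w\|_{Y_N}\le2\sup\|e\|_{Y_N}$. On this ball $\|w\|_{X_N}\lesssim\zeta N^{-2\gamma}$, so $\|u+U+w\|_{X_N}\le\eta$ for small $\zeta$. By~\eqref{eq:T1} the map sends the ball to itself and contracts by the factor $\frac12$.

The iteration starting at $0$ converges uniformly in $\lambda$. Hence the fixed point $w$ is holomorphic in $\lambda$, is real for real $\lambda$, and vanishes when $\lambda_j=0$. The function $u_j=u+U+w$ satisfies~\eqref{eq:ind1} and the first part of~\eqref{eq:ind2}, with $C_1$ independent of $j$ and $\zeta$. By~\eqref{eq:mono},
\[
 \|u_j\|_{X_K}\lesssim C_1\zeta\sum_{\ell\ge0}N_\ell^{-2\gamma}\qquad\text{for all }K\ge N_j.
\]
We fix $\zeta$ so small that this is at most $\eta/2$. This closes the induction.

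\emph{Step 5: Passage to the limit.}
By~\eqref{eq:prob}, the event $\bigcap_j\Omega_j$ has probability at least $1-Ce^{-c/\delta^2}$. On this event $u_j(1,\dots,1)$ converges in $X$ by~\eqref{eq:ind2}, and $\sum_jz_j$ converges in $X$ to $z^\omega$ by~\eqref{eq:event}. By~\eqref{eq:Holder} the sources converge in $S$. The limit therefore solves the equation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Cauchy}]
Take $I=\R$, so that $\Theta=1$. Proposition~\ref{prop:main} gives a solution $u\in X$ of~\eqref{eq:int} with the stated probability. It stays in the coordinate chart because $\eta$ is small, and~\eqref{eq:decay} is part of the norm of $X$.

By~\eqref{eq:Holder} we have $\Box u\in S\subset L^1(\R,L^2\cap\dot H^{-1})$. The free evolution is uniformly bounded on $\cH$. Hence $u[\cdot]$ is continuous in $H^1\times L^2$, and the Duhamel integrals up to $\pm\infty$ converge. This gives the free waves $z_\pm$.

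Let $\tilde u$ be another Lipschitz solution as in the theorem, and put $w=u-\tilde u$. As long as $\tilde u$ stays in a compact subset of the chart, we have $|\Box w|\lesssim|\bD w|$. The energy inequality and Gronwall's lemma show that $w=0$ near any time at which $w[t]=0$. Thus $w$ vanishes identically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:final}]
Take $I=[T,\infty)$ and apply Proposition~\ref{prop:main} to $\Theta f$, where $\Theta=\la T\ra^{-\nu/4}$. By~\eqref{eq:scaled} we obtain a solution of~\eqref{eq:int} with $\|u\|_X\le\eta\Theta^{-1}$, outside a set of probability at most $C\exp(-cT^{\nu/2}\delta^{-2})$. This probability tends to zero as $T\to\infty$, so almost every $\omega$ is covered by some integer $T$.

The solution stays in the chart since $\|u(t)\|_{L^\infty}\le\eta\Theta^{-1}\la t\ra^{-\rho}\le\eta$. The bound~\eqref{eq:decay} and the convergence to $z^\omega$ follow as in the previous proof.

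For uniqueness, let $u$ and $\tilde u$ be two solutions as in the statement. Put $w=u-\tilde u$ and
\[
 h(t)=\sup_{t'\ge t}\|\partial w(t')\|_{L^2}.
\]
Then $h(t)\to0$, and $\|w(t)\|_{L^{2d/(d-2)}}\lesssim h(t)$ by Sobolev's inequality. Also, $\partial u$ and $\partial\tilde u$ are bounded in $L^2\cap L^\infty\subset L^d$. Subtracting the equations and using~\eqref{eq:decay}, we find for large $t$
\[
 \Box w=-(\Gamma'(0)w)\,Q(u,u)+F,\qquad\|F(t)\|_{L^2}\lesssim t^{-1-2\nu}h(t).
\]
In particular $\|\Box w(t)\|_{L^2}\lesssim h(t)$.

Apply~\eqref{eq:NF} to the first term. The identity extends by mollification to Lipschitz functions with bounded d'Alembertian. Since $\|\Box u(t)\|_{L^d}\lesssim t^{-\rho}$, the function $\tilde w=w+\frac12(\Gamma'(0)w)(u,u)$ satisfies
\[
 \|\Box\tilde w(t)\|_{L^2}\lesssim t^{-1-2\nu}h(t),\qquad\|\partial(\tilde w-w)(t)\|_{L^2}\lesssim t^{-\rho}h(t).
\]
The energy inequality from $t=\infty$ gives $h(t)\lesssim t^{-2\nu}h(t)$. Hence $w=0$ for large $t$. The local uniqueness argument from the proof of Theorem~\ref{thm:Cauchy} extends this to $[T,\infty)$.
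\end{proof}

\end{document}
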